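\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\renewcommand\Im{\mathop{\rm Im}}
\renewcommand\Re{\mathop{\rm Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Splitting of resonant caustics\\ near the boundary of an algebraic billiard table}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that an algebraic convex billiard table with an integrable rational caustic of rotation number $1/q$ for every large $q$ is an ellipse. We assume no closeness to an ellipse, no symmetry and no foliation by caustics. If the complexified boundary is non-singular and is not a conic, only finitely many such caustics exist. We also prove the exponentially small asymptotic formula for the lengths of periodic trajectories conjectured by Mart\'in, Ram\'irez-Ros and Tamarit-Sariol, including the non-vanishing of its Stokes constant.
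\end{abstract}

\tableofcontents
\newpage

Birkhoff's conjecture asserts that ellipses are the only integrable convex billiards. Avila, De Simoi and Kaloshin \cite{ADK} introduced a weak notion of integrability, which requires only invariant curves of periodic points with rotation numbers $1/q$. Under this hypothesis and its variants the conjecture is known for tables close to an ellipse \cite{ADK,KS,Koval,Huang}. The global results need much more: a polynomial integral \cite{BM17,Gl21}, a complex algebraic caustic \cite{Gl25}, or a foliation by invariant curves, as in \cite{BM22} and in the recent preprints \cite{OAI} on the near-boundary conjecture. They do not apply to a discrete sequence of invariant curves.

The obstruction to the existence of one such curve is very small. It lies beyond all orders in $1/q$ \cite{MM} and is exponentially small for an analytic table \cite{MRT1}. Tables which have a curve of this kind are dense \cite{KZ}. The Melnikov method detects the obstruction for a fixed $q$ near an ellipse (see e.g. \cite{PRR}). For a fixed table and $q\to\infty$, an asymptotic formula was conjectured in \cite{MRT2} on numerical grounds.

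We use the method that Gelfreich and Br\"annstr\"om \cite{GB} applied to the saddle-centre bifurcation, following \cite{Laz84,G99}. The map is formally interpolated by a flow, and the flow is followed to its complex singularities. There it is matched with a parameter-free parabolic map, whose Stokes constants determine the splitting.

\section{Introduction}

Let $\Gamma\subset\mathbb R^2$ be a closed analytic convex curve of positive curvature which lies in an irreducible algebraic curve $\mathcal C\subset\mathbb{CP}^2$. A {\em $(1,q)$-trajectory\/} is a billiard polygon in $\Gamma$ with $q$ sides and winding number one. By Birkhoff's theorem it exists for every $q\ge2$. We call $q$ {\em integrable\/} if there are infinitely many $(1,q)$-trajectories. This is the case if there is an integrable rational caustic of rotation number $1/q$, that is, a caustic whose tangent trajectories are all $(1,q)$-trajectories.

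In Section~\ref{Se:special} we define a finite set of {\em special points\/} on $\mathcal C$, and divide them into {\em strong\/} and {\em weak\/} ones. A weak point is a degenerate cusp. There are none if every local branch of $\mathcal C$ is smooth or is an ordinary cusp.

\begin{theorem}[Main Theorem]\label{Thm:main}
Suppose that $\Gamma$ is not an ellipse. Then there are $n$ and $q_0$ such that no $n$ consecutive integers greater than $q_0$ are all integrable. If $\mathcal C$ has no weak points, only finitely many $q$ are integrable.
\end{theorem}

In particular, a rationally integrable algebraic table is an ellipse. (We count circles as ellipses.)

Our second result measures the splitting. Let $\Delta_q$ be the difference between the largest and the smallest length of a $(1,q)$-trajectory. Let $\gamma(x)$ be the parametrisation of $\Gamma$ by Lazutkin's parameter \cite{Laz73},
\[
dx=L^{-1}\kappa^{2/3}ds,\qquad L=\oint_\Gamma\kappa^{2/3}ds ,
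\]
where $\kappa$ is the curvature. We will see that $\gamma$ continues analytically to a strip $|\Im x|<\rho$ without meeting a special point. On the upper boundary it reaches special points $P_1,\dots,P_n$ at
\[
x_j=\alpha_j+i\rho,\qquad \alpha_1,\dots,\alpha_n\ \mbox{ distinct modulo }1 .
\]
An {\em ordinary flex\/} is a smooth branch which has contact of order exactly three with its tangent, the tangent being neither isotropic nor the line at infinity.

\begin{theorem}[Asymptotic formula]\label{Thm:asym}
Suppose that $\Gamma$ is not an ellipse. Then, as $q\to\infty$,
\begin{equation}\label{Eq:asym}
\Delta_q=\frac{L^3}{q^{3}}\,e^{-2\pi\rho q}\left(\Bigl|\sum_{j=1}^n a_je^{2\pi iq\alpha_j}\Bigr|+o(1)\right).
\end{equation}
The constant $a_j$ depends only on the leading exponents of the branch at $P_j$ and on whether the branch is isotropic. If $P_j$ is an ordinary flex, then $a_j\ne0$.
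\end{theorem}

A generic curve of a given degree is non-singular, is transversal to the line at infinity, misses the circular points and has only ordinary flexes. The same holds for a generic curve with an axis of symmetry. The special points of such a curve are its flexes, so all $a_j\ne0$, and all finite flexes carry the same universal constant. In the symmetric case we place $x=0$ on the axis, and the sum becomes a sum of cosines without phases. This is the formula of \cite[Conjecture~1]{MRT2}. We do not address the other parts of that conjecture, which concern a Borel transform, the rarity of several frequencies, and odd periods in tables with two axes.

\begin{remark}\rm
The authors of \cite{MRT2} compare their measured exponent with $2\pi\delta$, where $\delta$ is the distance from the real axis to the nearest zero or singularity of $\kappa(x)$. They report that it is often smaller. When the $P_j$ are flexes we have $\rho\ge\delta$, so that report disagrees with (\ref{Eq:asym}). We have not repeated their computation, but $\delta$ is easy to overestimate. For $\xi^2+\eta^2+\epsilon\eta^3=1$ with small $\epsilon$, a leading order calculation places the poles of $\kappa$ at $2\pi|\Im x|\approx\frac13|\log\epsilon|+1.14$, and its zeros already at $\frac13|\log\epsilon|+0.30$. This calculation is not used below.
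\end{remark}

A new difficulty in Theorem~\ref{Thm:main} is that a closed orbit passes several singularities, whose contributions may cancel. Moreover, for a general branch we cannot show that the {\em first\/} Stokes constant is non-zero. The argument has five steps.
\begin{enumerate}
\item We show that every curve other than a conic has a special point at a finite complex time.
\item We interpolate the billiard map by a flow, with estimates valid close to the special points.
\item We show that an orbit which passes a special point receives a kick, described by a parabolic germ in one variable or, at a weak point, by a Melnikov sum.
\item We prove that no kick is identically zero.
\item We compose the kicks into a return map. A transcendence argument shows that kicks at strong points cannot compensate each other.
\end{enumerate}

Section~\ref{Se:overview} states the intermediate results and derives both theorems from them. Section~\ref{Se:interp} carries out the first two steps, Section~\ref{Se:passage} studies the passage near a special point, and Section~\ref{Se:stokes} treats the parabolic germs.

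\section{Overview of the proof}\label{Se:overview}

From now on $\Gamma$ is not an ellipse. The letters $c$ and $C$ denote non-zero constants which may change from line to line. In inequalities they are positive, $c$ small and $C$ large.

\subsection{Special points}\label{Se:special}

Points of $\mathcal C$ are understood as points of its normalisation. As in the work on polynomial integrability \cite{BM17,Gl21}, we classify them by their leading exponents. Let $\xi,\eta$ be Cartesian coordinates, $z=\xi+i\eta$ and $w=\xi-i\eta$. A point is {\em isotropic\/} if it is a zero or a pole of $dw/dz$. After a complex Euclidean motion the branch at a point takes the form
\[
\begin{array}{lll}
\xi=t^a,&\eta=ct^b(1+O(t))&\mbox{(non-isotropic point),}\\[2pt]
z=t^a,&w=ct^b(1+O(t))&\mbox{(isotropic point),}
\end{array}
\]
where $a<b$ are non-zero integers, and $z,w$ may have been exchanged. Substitution gives
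\begin{equation}\label{Eq:theta}
dx=ct^{\vartheta-1}(1+O(t))\,dt,\qquad
\vartheta=\frac{2b-a}3\quad\mbox{or}\quad\vartheta=\frac{a+b}6
\end{equation}
respectively. A point is {\em regular\/} if it is non-isotropic with $(a,b)=(1,2)$ or $(-1,1)$, or isotropic with $(a,b)=(1,2)$. It is {\em remote\/} if $\vartheta\le0$. The finitely many remaining points are {\em special}. A special point is {\em weak\/} if $(a,b)$ is a multiple of a regular pair of the same kind, and {\em strong\/} otherwise.

\begin{proposition}\label{Pro:strip}
There are $\rho\in(0,\infty)$ and points $x_j=\alpha_j+i\rho$, $1\le j\le n$, $n\ge1$, with the following property. Let $d(x)$ be the minimum of $1$ and the distance from $x$ to $\{x_j,\bar x_j\}_j+\mathbb Z$. Then $\gamma$ extends holomorphically to
\[
\mathcal S=\{\,x:|\Im x|<\rho+c\,d(x)\,\}
\]
and takes regular values there. It tends to a special point $P_j$ as $x\to x_j$.
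\end{proposition}

We choose the origin so that $0<\alpha_1<\dots<\alpha_n<1$ and $\gamma$ has no isotropic values on the imaginary axis.

\subsection{Formal interpolation}

The chord from $\gamma(x)$ to $\gamma(x+y)$ has coordinates $(x,y)$. By \cite{Laz73} the billiard map is
\begin{equation}\label{Eq:Laz}
F(x,y)=(x+y,\ y+O(y^4)).
\end{equation}
The chord length is a generating function. Its mixed derivative defines the invariant area form $\frac14L^3\Omega$, where $\Omega=y(1+O(y^2))\,dx\wedge dy$.

\begin{proposition}\label{Pro:nf}
The map $F$ extends to a complex surface which contains $\mathcal S$ as a curve of fixed points. The surface is covered by the chart $(x,y)$ and by one extra chart for each $x\in\mathcal S$ with isotropic $\gamma(x)$. For every $N$ the charts carry holomorphic coordinates $(X,Y)$, which together cover the region $X\in\mathcal S$, $|Y|<c\,d(X)$, such that
\[
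F(X,Y)=(X+Y,\ Y)+O\bigl(|Y|^{N+1}d(X)^{-N}\bigr).
\]
On overlaps these coordinates agree up to $O(|Y|^{N+1})$. In the chart $(x,y)$ they are real on the real domain, $X-x$ and $Y$ are $1$-periodic in $x$, and $X=x+O(y^2/d)$, $Y=y+O(y^3/d^2)$.
\end{proposition}

\subsection{Complex matching}

Let $h=1/q$ and $M=\lfloor q^\varepsilon\rfloor$. The exponent $\varepsilon\in(0,\frac12)$ is fixed in Section~\ref{Se:weak} and does not depend on $N$. We call a quantity {\em negligible\/} if it is $O(q^CM^{-N})$ with $C$ independent of $N$. We take $N$ so large that negligible quantities are smaller than all the powers of $h$ which occur below.

Near $x_j$ we use the variables $Z=q(X-x_j)$ and $E=qY$. Consider the orbit which starts at $(Z,E)=(E(\tau-M),E)$, and write its position after $2M$ steps as $(E'(\tau'+M),E')$. Define the {\em splitting functions}
\[
T_j(\tau,E)=\tau'-\tau,\qquad \Theta_j(\tau,E)=E'-E .
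\]
We call $s=-\Im\tau$ the {\em depth\/} of the orbit.

\begin{proposition}\label{Pro:match}
There are numbers $s_0$, $\nu_j\ge0$ and $c_{jk}$ such that for $|\Re\tau|\le10$, $s_0\le s\le2M$ and $|E-1|\le c$, up to negligible terms,
\[
T_j=O(e^{-2\pi s}),\qquad
\Theta_j=h^{\nu_j}\sum_{k\ge1}c_{jk}(E,h)\,e^{-2\pi ik\tau}.
\]
The coefficients are holomorphic in $E$, are bounded by $Ce^{2\pi k(s_0-1)}$, and tend to $c_{jk}$ as $(E,h)\to(1,0)$.
\end{proposition}

\begin{theorem}[Stokes constants]\label{Thm:stokes}
\
\begin{enumerate}
\item[\rm(a)] If $P_j$ is strong, then $\nu_j=0$. The numbers $c_{jk}$, $k\ge1$, depend only on $b/a$ and on whether $P_j$ is isotropic. They are not all zero.
\item[\rm(b)] If $P_j$ is an ordinary flex, then $c_{j1}\ne0$.
\item[\rm(c)] If $P_j$ is weak, then $\nu_j>0$, $T_j\to0$ as $h\to0$, and $c_{jk}\ne0$ for all large $k$. If $\nu_j=1$, then also $c_{j1}\ne0$.
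\end{enumerate}
\end{theorem}

We put
\[
\nu=\min_j\nu_j,\qquad S_k(q)=\sum_{j:\ \nu_j=\nu}c_{jk}\,e^{2\pi ikq\alpha_j}.
\]

\subsection{The return map}

For an orbit $(X_l,Y_l)$ let $\varphi_l=qX_l-l$ and $I_l=q(qY_l-1)$. The return map is $R(\varphi_0,I_0)=(\varphi_q,I_q)$. It is $F^q$ followed by the shift $x\mapsto x-1$, so it commutes with $F$. We study it for $|\Re\varphi|\le6$ and $|I|\le1$. By real symmetry we may assume $\Im\varphi\ge0$.

As long as $d(X_l)\ge cMh$, Proposition~\ref{Pro:nf} gives $\varphi_{l+1}=\varphi_l+hI_l$ and $I_{l+1}=I_l$ up to negligible terms. Hence for $\Im\varphi\le\rho q-M$ the map $R$ differs negligibly from $(\varphi+I,I)$.

For larger $\Im\varphi$ we apply Proposition~\ref{Pro:match} in each window $|l-l_j|\le M$, where $l_j=\lfloor q\alpha_j\rfloor$. Extrapolate the incoming and outgoing phases linearly to the time $l_j$, and call the results $\varphi$ and $\varphi'$. Then $E=1+hI$ and
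\[
E\tau=\varphi+l_j-qx_j,\qquad E'\tau'=\varphi'+l_j-qx_j .
\]
So, up to negligible terms, $R$ is an alternating composition of $n+1$ shears and $n$ kicks. The shears are
\[
(\varphi,I)\mapsto\bigl(\varphi+(\alpha_{j+1}-\alpha_j+O(h))I,\ I\bigr),\qquad \alpha_0=0,\quad\alpha_{n+1}=1,
\]
and their coefficients add up to exactly $1$. The kicks are
\begin{equation}\label{Eq:kick}
(\varphi,I)\mapsto\bigl(\varphi+E'T_j+\tau\Theta_j,\ I+q\Theta_j\bigr),
\qquad \tau=\varphi+l_j-qx_j+O(Mh).
\end{equation}
A kick changes $\varphi$ by $O(se^{-2\pi s})$.

The next lemma is a complex version of the loop construction in \cite{MM}.

\begin{lemma}\label{Le:D}
Let $B\le\rho q-s_0-3$. Suppose that for $|\Im\varphi|\le B+2$ and $|I|\le2$ each kick changes each variable by less than $1/(10n)$. Then for $|\Re\varphi|\le6$, $|\Im\varphi|\le B$ there is a unique $I(\varphi)$ in the unit disc such that
\[
R(\varphi,I(\varphi))=(\varphi,\ I(\varphi)+D(\varphi))
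\]
for some $D(\varphi)$. Both functions are holomorphic. The $(1,q)$-trajectories are the orbits of the points $(\varphi,I(\varphi))$, where $\varphi\in[-1,1]$ is a zero of $D$. If $q$ is integrable, then $D\equiv0$.
\end{lemma}

\begin{proof}
The first component of $R$ differs from $\varphi+I$ by less than $1/2$, so Rouch\'e's theorem gives $I(\varphi)$. A $(1,q)$-trajectory has a side with $y\le h$. By (\ref{Eq:Laz}) all its sides then have $y=h+O(h^3)$, so $I=O(h)$. One of them has $|\varphi|\le1$ and is a fixed point of $R$. The converse is clear. If $q$ is integrable, $D$ has infinitely many zeros in $[-1,1]$.
\end{proof}

We first apply the lemma near the height $B_q=\rho q-\frac5\pi\log q$, where $e^{-2\pi s}$ is of order $h^{10}$. For $|\Im\varphi|\le B_q+10$ we have
\begin{equation}\label{Eq:R}
R(\varphi,I)=(\varphi+I,I)+O(h^8),\qquad I(\varphi)=O(h^8).
\end{equation}
Along the orbit of $(\varphi,I(\varphi))$ all kicks therefore occur at the phase $\varphi+o(1)$. Adding them we obtain
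\begin{equation}\label{Eq:top}
D(\varphi)=h^{\nu-1}e^{-2\pi\rho q}e^{-2\pi i\varphi}\bigl(S_1(q)+o(1)\bigr),\qquad|\Im\varphi-B_q|\le5 .
\end{equation}

\subsection{Proof of the main theorem}

We use a theorem of Ax \cite{Ax}: {\em if holomorphic germs $f_1,\dots,f_r$ of one variable, $r\ge1$, are linearly independent over $\mathbb Q$ modulo constants, then the field $\mathbb C(f_1,\dots,f_r,e^{f_1},\dots,e^{f_r})$ has transcendence degree at least $r+1$ over $\mathbb C$.}

\medskip\noindent{\em Case $\nu<1$.} This case includes all curves without weak points. Suppose that infinitely many $q$ are integrable. We go to the depth at which the kicks are comparable with the shears.

By Theorem~\ref{Thm:stokes} we can choose $k_j$ with $c_{jk_j}\ne0$. Define $s_q$ by
\[
\sum_{j=1}^n\sum_{k\le k_j}h^{\nu_j-1}|c_{jk}(1,h)|\,e^{-2\pi ks_q}=1 .
\]
Then $s_q\to\infty$ and $s_q=O(\log q)$. Put $\varphi=\psi+i(\rho q-s_q)$ with $\Im\psi\le0$. Since $h^{\nu_j-1}e^{-2\pi k_js_q}$ is bounded, the harmonics with $k>k_j$ contribute $O(e^{-2\pi s_q})$ to $q\Theta_j$. By the Cauchy estimate, replacing $c_{jk}(1+hI,h)$ with $c_{jk}(1,h)$ causes an error of the same size. So along a subsequence of integrable $q$ the kicks converge to
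\[
(\psi,I)\mapsto\bigl(\psi,\ I+U_j(e^{-2\pi i\psi})\bigr).
\]
Here the $U_j$ are polynomials without constant terms, and they are not all zero.

Lemma~\ref{Le:D} applies with $B=\rho q-s_q-C$ and gives $D\equiv0$. By Montel's theorem the limit of $R$ has a holomorphic curve of fixed points $(\psi,I(\psi))$. Let $\psi_j(\psi)$ be the phase at the $j$th kick, and let $\mathcal J=\{j:U_j\ne0\}$.

Between two cyclically consecutive kicks from $\mathcal J$ the variable $I$ is constant. It equals the increment of the phase divided by the positive increment of $\alpha$. This has two consequences. First, $\psi$ is a linear combination of the $\psi_j$, $j\in\mathcal J$, so they are not all constant. Let $r\ge1$ be their rank over $\mathbb Q$ modulo constants. Second, each $U_j(e^{-2\pi i\psi_j})$ is a linear combination of the same functions. Hence all $e^{-2\pi i\psi_j}$, $j\in\mathcal J$, are algebraic over $\mathbb C(\psi_j:j\in\mathcal J)$. This field has transcendence degree at most $r$, which contradicts Ax's theorem. So only finitely many $q$ are integrable.

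\medskip\noindent{\em Case $\nu\ge1$.} If $\nu=1$, let $k=1$. By (\ref{Eq:top}), $S_1(q)\to0$ along the integrable $q$.

If $\nu>1$, all $P_j$ are weak and all kicks tend to zero. Lemma~\ref{Le:D} applies with $B=\rho q-s_0-3$, and $I(\varphi)\to0$. On the line $\Im\psi=-s_0-4$ we get
\[
h^{1-\nu}D(\psi+i\rho q)=\sum_{k\ge1}S_k(q)e^{-2\pi ik\psi}+o(1).
\]
So $S_k(q)\to0$ along the integrable $q$, for every $k$. In this case let $k$ be a large prime.

In both cases the numbers $e^{2\pi ik\alpha_j}$ are distinct, and the coefficients of $S_k$ are non-zero by Theorem~\ref{Thm:stokes}(c). The Vandermonde matrix of these numbers is invertible, so $\max_{1\le l\le n}|S_k(q+l)|\ge c$ for all $q$. Hence $q+1,\dots,q+n$ cannot all be integrable when $q$ is large. This proves Theorem~\ref{Thm:main}.\qed

\subsection{Asymptotic formula for the lengths}

Put $a_j=c_{j1}/(2\pi i)$ at strong points and $a_j=0$ at weak ones. Let $S=2\pi i\sum_j a_je^{2\pi iq\alpha_j}$ and $\tilde D=he^{2\pi\rho q}D$. By (\ref{Eq:top}),
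\begin{equation}\label{Eq:top2}
\tilde D(\varphi)=e^{-2\pi i\varphi}(S+o(1)),\qquad|\Im\varphi-B_q|\le5 .
\end{equation}
To bring this estimate to the real axis we show that $D$ is nearly periodic, with a small {\em relative\/} error.

Let $p=(\varphi,I(\varphi))$ with $|\Re\varphi|\le4$, $|\Im\varphi|\le B_q+1$. The map $F$ differs negligibly from $(\varphi+1+hI,I)$ in the $C^1$ norm. Hence
\[
R(Fp)-Fp=F(Rp)-Fp=D(\varphi)\,\bigl(O(h),\ 1+O(h^8)\bigr).
\]
The phase of $Fp$ is $\varphi'=\varphi+1+O(h^8)$. The estimate (\ref{Eq:R}) can be differentiated. It shows that the point $(\varphi',I(\varphi'))$ is within $O(h|D(\varphi)|)$ of $Fp$, and then that
\begin{equation}\label{Eq:rel}
D(\varphi')=D(\varphi)\,(1+O(h^8)).
\end{equation}

Let $\mathcal M=1+\sup|\tilde D|e^{-2\pi|\Im\varphi|}$, with the supremum over $|\Re\varphi|\le1$, $|\Im\varphi|\le B_q$. By (\ref{Eq:rel}) and (\ref{Eq:top2}) the supremum over $|\Re\varphi|\le4$ is $O(\mathcal M)$. The Cauchy estimate now gives
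\[
\tilde D(\varphi+1)-\tilde D(\varphi)=O\bigl(h^8\mathcal Me^{2\pi|\Im\varphi|}\bigr),\qquad|\Re\varphi|\le2 .
\]
By Lemma~\ref{Le:per} below, $\tilde D$ differs from a $1$-periodic holomorphic function by $O(h^7\mathcal Me^{2\pi|\Im\varphi|})$. We compute the non-zero Fourier modes of that function on the lines $\Im\varphi=\pm(B_q-2)$, using (\ref{Eq:top2}) and real symmetry. For $|\Re\varphi|\le1$, $|\Im\varphi|\le B_q-3$ the result is
\[
\tilde D(\varphi)=g_0+Se^{-2\pi i\varphi}+\bar Se^{2\pi i\varphi}+o\bigl(\mathcal Me^{2\pi|\Im\varphi|}\bigr),
\]
where $g_0$ does not depend on $\varphi$. Since $D$ has a real zero, $g_0=O(1)+o(\mathcal M)$. Therefore $\mathcal M=O(1)+o(\mathcal M)$, and $\mathcal M$ is bounded. Using (\ref{Eq:rel}) again,
\[
\tilde D(\varphi)=g_0+2\Re(Se^{-2\pi i\varphi})+o(1)\qquad\mbox{on }[-3,3].
\]

Let $\varpi$ be the Liouville form of the real billiard, so that $F^*\varpi-\varpi$ is the differential of the chord length. Locally $\varpi=f(\varphi,I)\,d\varphi+dG$. Since $\Omega=h^4(1+o(1))\,d\varphi\wedge dI$, we have $\partial_If=\pm\frac14L^3h^4(1+o(1))$. Let $W(\varphi)$ be the total length of the $q$ chords starting from $p$, minus $G(Rp)-G(p)$. Then
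\[
W'(\varphi)=f(Rp)-f(p)=\pm\tfrac14L^3h^3e^{-2\pi\rho q}\,\tilde D(\varphi)(1+o(1)).
\]
So the critical values of $W$ are the lengths of the $(1,q)$-trajectories. The function $W$ takes equal values at two consecutive sides of a trajectory, hence $g_0\to0$. A primitive of $2\Re(Se^{-2\pi i\varphi})$ has oscillation $2|S|/\pi$. Unless $S$ is close to zero, $W$ has critical points near the extrema of this primitive. In either case (\ref{Eq:asym}) follows. Together with Theorem~\ref{Thm:stokes} this proves Theorem~\ref{Thm:asym}.\qed

\section{Interpolation of the complex billiard}\label{Se:interp}

\subsection{Singularities of the limit flow}

We prove Proposition~\ref{Pro:strip}. By (\ref{Eq:theta}), $|dx|$ is a complete metric on the complement of the remote points. Let $|\Im x|<\rho$ be the largest strip to which $\gamma$ extends with regular values. The map $\gamma$ is $1$-Lipschitz for this metric.

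Suppose that $\rho<\infty$. Then $\gamma$ has a non-remote limit $P$ at each boundary point $x_*$, and $x-x_*=ct^\vartheta(1+O(t))$ nearby. If $P$ is regular, then $\vartheta$ is $1$ or $\frac12$, and $\gamma$ is holomorphic at $x_*$. The points $x_*$ with a special limit are isolated, and there is at least one because $\rho$ is maximal. This gives the proposition.

Suppose that $\rho=\infty$. The image of $\gamma$ is open. It is also closed in the complement of the remote points, because each such point is joined to all nearby points by segments which are straight in $x$. So there are no special points. We show that $\mathcal C$ is then a conic.

The differential $(dx)^6$ is meromorphic, so $\sum_P(\vartheta-1)=2g-2$, where $g$ is the genus. A regular point contributes $-\frac12$ if it is isotropic and $0$ otherwise. A remote point contributes at most $-1$. Isotropic points exist, and complex conjugation pairs the zeros of $dw/dz$ with its poles. Hence $g=0$, and there are three possibilities. In each of them we apply the Riemann--Hurwitz formula to $dw/dz$, whose local degree is $b-a$. We also use $\deg\mathcal C=\sum_P\max(-a,0)$.
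\begin{enumerate}
\item There are four regular isotropic points and no remote ones. Then $dw/dz$ has degree $2$, so exactly two points have $(a,b)=(-1,1)$. Thus $\deg\mathcal C=2$.
\item There are two regular isotropic points and one non-isotropic point with $a=2b$. Then $dw/dz$ has degree $1$, so $b-a=1$ everywhere. The only point at infinity has $a=-2$, and $\deg\mathcal C=2$.
\item There are two isotropic points with $a=-b$. They absorb all the ramification of $dw/dz$, so $dz$ and $dw$ have no other zeros or poles. After a translation $z=t^{-b}$ and $w=ct^b$ in a global parameter, so $zw=c$.\qed
\end{enumerate}

\subsection{Charts and the model map}\label{Se:charts}

Let $m_-$ and $m_+$ be the slopes of two consecutive chords, and $m$ the slope of the tangent at their common end. In the coordinates $(\xi,\eta)$ and $(z,w)$ respectively, the reflection law is
\begin{equation}\label{Eq:law}
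\arctan m_-+\arctan m_+=2\arctan m,\qquad m_-m_+=m^2 .
\end{equation}
The form $\Omega$ is a constant multiple of the mixed derivative of $\mathcal A$, the arc length minus the chord length. We write $f[\cdot,\cdot]$ for a divided difference.

\medskip\noindent{\em Regular non-isotropic points.} For $(a,b)=(1,2)$ the implicit function theorem shows that $F$ and $\Omega$ are holomorphic. For $(a,b)=(-1,1)$ write $\xi=1/t$, $\eta=f(t)$, $f'(0)\ne0$. Then $m_\pm=-tt_\pm f[t,t_\pm]$. After division by $t$ the law (\ref{Eq:law}) is a holomorphic equation whose linear part is a multiple of $t_+-2t+t_-$. The function
\[
\mathcal A=\int\bigl(\sqrt{1+m^2}-1\bigr)d\xi-\Bigl(\sqrt{1+m_+^2}-1\Bigr)(\xi_+-\xi)
\]
is holomorphic in $(t,t_+)$ as well.

\medskip\noindent{\em Regular isotropic points.} Here we use the directions of the chords as variables, as in \cite{BM17}. Let $w=pz-f(p)$ be the tangent of slope $p$, so that $f''(0)\ne0$. The line of slope $\mu^2$ through the point of tangency is $w=\mu^2z-\Lambda$, where
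\begin{equation}\label{Eq:Lambda}
\Lambda(\mu,p)=f(p)+(\mu^2-p)f'(p).
\end{equation}
Since $\partial_p\Lambda=(\mu^2-p)f''(p)$, this line meets the branch again at a point $p_+=2\mu^2-p+\dots$ which is holomorphic in $(p,\mu^2)$. By (\ref{Eq:law}), consecutive chords of slopes $\mu_-^2$ and $\mu^2$ meet at $p=\mu_-\mu$. So $\mu_+=p_+/\mu=2\mu-\mu_-+\dots$ is holomorphic in $(\mu_-,\mu)$. The invariant area form on the space of lines is a multiple of
\[
\mu^{-2}d\mu\wedge d\Lambda=(\mu-\mu_-)f''(\mu_-\mu)\,d\mu\wedge d\mu_- .
\]
Thus $(\mu_-,\mu)$ is the extra chart. On the diagonal, $\mu=\sqrt p$ is a local coordinate equivalent to $x$. Near the punctured diagonal the chart is equivalent to $(x,y)$.

\medskip\noindent{\em Special points.} Substitute $t=\delta\tilde t$. Divide the slopes by $\delta^{b-a}$, the variables $x-x_j$ and $y$ by $\delta^\vartheta$, and $\mathcal A$ by $\delta^{3\vartheta}$. The rescaled reflection law and the rescaled $\mathcal A$ are holomorphic in $\delta$ at $0$, for $\tilde t$ in a compact set away from $0$ and $|\tilde t_\pm-\tilde t|<c$. So the rescaled $F$ and $\Omega$ converge with error $O(\delta)$.

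The limit $F_0$ is the {\em model map}. It is the billiard on the curve $(t^a,t^b)$, written in the coordinate $x=t^\vartheta$, with the law
\begin{equation}\label{Eq:modellaw}
m_-+m_+=2m\quad\mbox{(non-isotropic)},\qquad m_-m_+=m^2\quad\mbox{(isotropic)}.
\end{equation}
It commutes with dilations of $(x,y)$, and its area form is homogeneous of degree~$3$.

\subsection{Formal energy-time coordinates}

We prove Proposition~\ref{Pro:nf}, using the interpolating Hamiltonian of \cite{MM}. Consider formal series in $y$ (or in $\mu-\mu_-$) with holomorphic coefficients. The operator $F^*-1$ raises the order of such a series. So $V=\log F^*$ is a formal vector field which does not depend on the chart, and $F$ is its time one map.

Since $V$ preserves $\Omega$, there is a unique $H$ which vanishes on $\mathcal S$ and satisfies $dH=\iota_V\Omega$. Put $Y=(3H)^{1/3}=y+O(y^3)$. Define $X$ by $VX=Y$ and $X|_{x=0}=0$. This means integrating the form
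\[
\frac{Y}{Vx}\,dx=(1+O(Y^2))\,dx
\]
at constant $Y$. Its coefficients are holomorphic in every chart and $\mathcal S$ is simply connected, so $X$ is well defined. We have $F(X,Y)=(X+Y,Y)$ and $\Omega=Y\,dX\wedge dY$. The shift $x\mapsto x+1$ adds to $X$ a series $\ell(Y)=1+O(Y^2)$. We divide both $X$ and $Y$ by $\ell(Y)$, and truncate them at order $N$ in each chart.

It remains to obtain estimates near $x_j$. The coefficients of $H$ and $V$ at a point depend only on the germs of $F$ and $\Omega$ there, and their construction commutes with rescaling. Hence for $k\ge2$ the coefficient of $y^k$ in $Y$ is
\begin{equation}\label{Eq:coef}
(x-x_j)^{1-k}\bigl(c_k+O(d^{\,\varepsilon_0})\bigr),
\end{equation}
where $c_k$ comes from the model and $\varepsilon_0>0$ does not depend on $k$. Integration gives the same form for $X$. No logarithm appears at leading order, because $Y/Vx$ has no term linear in $Y$. The constants of integration and the division by $\ell$ affect only the error term.

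The functions $X\circ F-X-Y$ and $Y\circ F-Y$ are therefore $O(d)$ for $|y|<cd$. They vanish to order $N+1$ at $y=0$, and the Schwarz lemma gives the required estimate. By (\ref{Eq:coef}), $(X,Y)$ are coordinates for $|y|<cd$, after a decrease of the constant in $\mathcal S$.\qed

\section{Passage near a special point}\label{Se:passage}

\subsection{Nearly periodic functions}

We need a version of Lazutkin's lemma on first order difference equations (see \cite{Laz84,G99}).

\begin{lemma}\label{Le:per}
Let $\omega\in\{0,2\pi\}$. Let $f$ be holomorphic for $|\Re\tau|\le3$, $B_1-1\le\Im\tau\le B_2+1$, and suppose that $|f(\tau+1)-f(\tau)|\le\epsilon e^{\omega|\Im\tau|}$ for $|\Re\tau|\le2$. Then there is a $1$-periodic holomorphic function $g$, depending linearly on $f$, such that
\[
|f-g|\le C\epsilon(B_2-B_1+1)e^{\omega|\Im\tau|}\qquad\mbox{for }|\Re\tau|\le1,\ B_1\le\Im\tau\le B_2 .
\]
\end{lemma}

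\begin{proof}
For $0<\Re\tau<1$ put
\[
u(\tau)=\frac1{2i}\int_{i(B_1-1)}^{i(B_2+1)}\bigl(f(t+1)-f(t)\bigr)\frac{\cos\omega\tau}{\cos\omega t}\cot\pi(t-\tau)\,dt .
\]
By the residue theorem the analytic continuation of $u$ satisfies $u(\tau+1)-u(\tau)=f(\tau+1)-f(\tau)$. Take $g=f-u$. To bound $u$, deform the path away from the poles of the cotangent within $|\Re t|\le\frac18$, where $|\cos\omega t|\ge ce^{\omega|\Im t|}$.
\end{proof}

\subsection{Fourier expansion of the splitting functions}

Number the points of the orbit by $l=-M,\dots,M$ and put $\tau_l=Z_l/E_l-l$. By Proposition~\ref{Pro:nf},
\begin{equation}\label{Eq:steps}
\tau_{l+1}-\tau_l=O(|Z_l|^{1-N}),\qquad E_{l+1}-E_l=O(|Z_l|^{-N}).
\end{equation}
Let $|\Re\tau|\le13$ and $s_0-4\le s\le3M+2$, with $s_0$ large. Induction on $l$ shows that $|\tau_l-\tau|\le1$ and $|E_l-1|\le2c$. So $X_l$ stays in $\mathcal S$, and $|Z_l|$ is comparable with $s+|l|$. Summing (\ref{Eq:steps}) we get $T_j,\Theta_j=O(s^{2-N})$.

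Now shift the orbit by one step. By (\ref{Eq:steps}) at $l=\pm M$ and the Cauchy estimate, $T_j$ and $\Theta_j$ change by $O(M^{1-N})$ under $\tau\mapsto\tau+1$. By Lemma~\ref{Le:per} they are periodic up to negligible terms. At depth $3M$ they are negligible, so the modes $e^{-2\pi ik\tau}$ with $k\le0$ are negligible for $s\le2M$. The modes with $k\ge1$ are computed at depth $s_0-1$.

Thus Proposition~\ref{Pro:match} follows once we show that $h^{-\nu_j}\Theta_j$ converges uniformly at bounded depth.

\subsection{Strong points}

For the model map the same estimates show that the limits
\[
\Phi^\pm=\lim_{l\to\pm\infty}\Bigl(\frac XY\circ F_0^l-l\Bigr),\qquad Y^\pm=\lim_{l\to\pm\infty}Y\circ F_0^l
\]
exist when $\pm x/y$ is large and lies outside a sector around the negative axis. They are homogeneous of degrees $0$ and $1$, and $\Phi^\pm=x/y+o(1)$. Where $\Im(x/y)<-C$ both pairs are defined, and $\Phi^+=\chi(\Phi^-)$ with
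\[
\chi(\tau)=\tau+\sum_{k\ge1}\chi_ke^{-2\pi ik\tau}.
\]
Since $F_0$ preserves its area form, this form equals $(Y^\pm)^2d\Phi^\pm\wedge dY^\pm$ for either sign. Contracting with the generator of dilations gives $(Y^+)^3d\Phi^+=(Y^-)^3d\Phi^-$.

By (\ref{Eq:steps}), the steps with $|l|\ge l_0$ contribute $O(l_0^{2-N})$ to $T_j$ and $\Theta_j$, uniformly in $h$. On the remaining steps the rescaled map and coordinates converge to those of the model, by Section~\ref{Se:charts} and (\ref{Eq:coef}). Therefore
\begin{equation}\label{Eq:limit}
T_j\to\chi(\tau)-\tau,\qquad\Theta_j\to E\bigl(\chi'(\tau)^{-1/3}-1\bigr).
\end{equation}
At a strong point we take $\nu_j=0$. Then $c_{j1}=\frac{2\pi i}3\chi_1$, and the $c_{jk}$ all vanish only if $\chi=\mathrm{id}$.

\subsection{Weak points}\label{Se:weak}

A weak branch has one of the following forms.
\begin{enumerate}
\item $\eta=f(p)$, where $p=\xi$ and $f=cp^2+\dots$
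\item $\eta=f(p)$, where $p=1/\xi$ and $f=cp+\dots$
\item The tangent of slope $p$ is $w=pz-f(p)$, where $f=cp^2+\dots$
\end{enumerate}
Since $p$ is not a local parameter on the normalisation, the Puiseux series $f$ contains a non-integer power. Let $p^\lambda$ be the first one. Put $\nu_j=\lambda-2$, $\lambda-1$ or $2(\lambda-2)$ respectively. The preceding terms of $f$ define a regular branch. Its map $F^0$ and its truncated integral $Y^0$ are holomorphic at the origin, and $Y^0\circ F^0-Y^0$ is negligible. We may ignore the division by $\ell(Y)$, which multiplies $\Theta_j$ by $1+O(h^2)$.

Let $u=p$ in the first two cases and $u=\mu$ in the third, normalised so that $x-x_j\sim u$. Let $v=u_+-u$. In all three cases the model map is $(u,v)\mapsto(u+v,v)$, so $T_j\to0$ by (\ref{Eq:limit}).

The rescaled map and area form depend holomorphically on the scale and on a factor inserted in front of the tail of $f$. After rescaling, this tail has size $|u|^{\nu_j}$. Hence for $|v|<c|u|$, and after a decrease of $\varepsilon_0$,
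\[
F-F^0=\bigl(0,\ G(u,v)+O(|u|^{1+\nu_j+\varepsilon_0})\bigr),\qquad
Y-Y^0=Y^1(u,v)+O(|u|^{1+\nu_j+\varepsilon_0}).
\]
Here $G$ and $Y^1$ are homogeneous of degree $1+\nu_j$, and $Y^1$ is a polynomial in $v$. Write $G(\tau)$ and $Y^1(\tau)$ for their values at $(\tau,1)$. The approximate invariance of $Y$ gives
\begin{equation}\label{Eq:cohom}
G(\tau)+Y^1(\tau+1)-Y^1(\tau)=O(\tau^{\nu_j-N}).
\end{equation}

In units of $h$, the orbit stays within $O(h^{\varepsilon_0}M^C)$ of the orbit of the model, where $C$ does not depend on $N$. We choose $\varepsilon$ so small that all errors of this form tend to zero. Summing the increments of $Y^0$ we obtain
\[
\frac{\Theta_j(\tau,E)}{h^{\nu_j}E^{1+\nu_j}}=\sum_{l=-M}^{M-1}G(\tau+l)+Y^1(\tau+M)-Y^1(\tau-M)+o(1).
\]
In the third case $\tau$ is to be replaced by $\tau-\frac12$ on the right. By (\ref{Eq:cohom}) the right hand side converges. This completes the proof of Proposition~\ref{Pro:match}.

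For a large $r$, the $r$th derivative of the limit is $\sum_{l\in\mathbb Z}G^{(r)}(\tau+l)$. So $c_{jk}$ is a non-zero multiple of $\int G^{(r)}(\tau)e^{2\pi ik\tau}d\tau$, taken along a line $\Im\tau=-C$. For this purpose we may shift any term of $G$ by an integer. We denote the resulting equivalence by $\equiv$. By (\ref{Eq:modellaw}) and (\ref{Eq:Lambda}), the leading order equations are
\begin{gather*}
f[p,p_+]+f[p_-,p]=2f'(p),\qquad p_+f[p,p_+]+p_-f[p_-,p]=2pf'(p),\\
\Lambda(\mu,\mu\mu_+)=\Lambda(\mu,\mu_-\mu).
\end{gather*}
We linearise them in the direction $g(p)=p^\lambda$ at the configuration $\tau-1,\tau,\tau+1$. Up to a non-zero factor, $G$ is equivalent respectively to
\begin{align*}
2g'(\tau)-g(\tau+1)+g(\tau-1)&\equiv2\lambda\tau^{\lambda-1},\\
2\tau g'(\tau)+2g(\tau)-(\tau+1)g(\tau+1)+(\tau-1)g(\tau-1)&\equiv2(\lambda+1)\tau^\lambda,\\
\tau^{-2}\bigl[g(p_+)-\tau g'(p_+)-g(p_-)-\tau g'(p_-)\bigr]&\equiv-\frac d{d\tau}\bigl(\tau(\tau+1)\bigr)^{\lambda-1},
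\end{align*}
where $p_\pm=\tau(\tau\pm1)$ in the last line.

In the first two cases $\nu_j\notin\mathbb Z$, and Hankel's integral for the reciprocal Gamma function shows that $c_{jk}\ne0$ for all $k$. In the third case $c_{jk}$ is a non-zero multiple of the Bessel function $J_{1/2-\lambda}(\pi k)$. This follows by expanding $(\tau^2-\frac14)^{\lambda-1}$ at infinity and integrating term by term. As $k\to\infty$,
\[
|J_{1/2-\lambda}(\pi k)|=\frac{\sqrt2}{\pi\sqrt k}\Bigl(\bigl|\sin\tfrac{\pi\lambda}2\bigr|+o(1)\Bigr),
\]
which is non-zero for large $k$. Finally, $\nu_j=1$ means $\lambda=\frac52$, and $J_{-2}(\pi)=J_2(\pi)\ne0$ because the first positive zero of $J_2$ exceeds $5$. This proves Theorem~\ref{Thm:stokes}(c).\qed

\section{Stokes constants of the model maps}\label{Se:stokes}

\subsection{Reduction to one variable}

Put $\beta=b/(b-a)$. At a special point $\beta\ne0,1$. The condition $\vartheta>0$ means that $\beta>-1$ in the non-isotropic case and $\beta>\frac12$ in the isotropic case. At a strong point we also have $\beta\ne\frac12,2$.

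Let $A$ be the slope of a chord divided by the slope of the tangent at its initial point. Then $A=1+c\,y/x+\dots$ with $c>0$. For a line of slope $m$, direct substitution shows that the intercept is a constant multiple of $m^\beta k(A)$, where
\[
k(A)=(\beta A+1-\beta)A^{-\beta},\qquad k'(A)=\beta(1-\beta)(A-1)A^{-\beta-1}.
\]
So reversing the chord acts by the local involution $\sigma\ne\mathrm{id}$ at $A=1$ defined by $k\circ\sigma=k$. By (\ref{Eq:modellaw}) the reflection acts by
\[
J(A)=2-A\quad\mbox{(non-isotropic)},\qquad J(A)=1/A\quad\mbox{(isotropic)}.
\]
Thus $F_0$ acts on $A$ by the parabolic germ $J\sigma$. The functions $\Phi^\pm$ are its Fatou coordinates, and $\chi$ is its \'Ecalle--Voronin invariant (see \cite{Milnor,Voronin}). They are real on the real axis, where $\Phi^+$ is defined for $A>1$ and $\Phi^-$ for $A<1$. Uniqueness of normalised Fatou coordinates gives
\begin{equation}\label{Eq:sym}
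\Phi^+=-\Phi^-\circ J=-1-\Phi^-\circ\sigma .
\end{equation}

If $\chi=\mathrm{id}$, then by real symmetry $\Phi^+$ and $\Phi^-$ are restrictions of one function $\Phi$ with a simple pole at $1$, and
\begin{equation}\label{Eq:Phi}
\Phi\circ J=-\Phi,\qquad\Phi\circ\sigma=-1-\Phi .
\end{equation}
To prove Theorem~\ref{Thm:stokes}(a) we show that this is impossible at a strong point. Classical results of this kind, such as \cite{Baker}, concern single-valued maps and do not cover $J\sigma$.

\subsection{The case $\beta>1/2$}

We work on the logarithmic cover, with $\theta=\arg A$. Let $K=(k-1)/(\beta(1-\beta))$ and $s_\beta=\beta^{-1}\sin\beta\theta$. Then $K\ge0$ on the positive axis, and
\begin{equation}\label{Eq:ImK}
\Im K=|A|^{-\beta}\bigl(|A|s_{\beta-1}-s_\beta\bigr).
\end{equation}
Since $|\beta-1|<\beta$, we have $0<s_\beta/s_{\beta-1}<1$ for $0<|\theta|<\pi/\beta$. In the sector $|\theta|<\pi/\beta$ consider
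\[
\mathcal U=\{|A|<s_\beta/s_{\beta-1}\},\qquad\Sigma=\{|A|=s_\beta/s_{\beta-1}\},\qquad\Pi=\{|A|>1\}.
\]
By (\ref{Eq:ImK}) and boundary correspondence, $K$ maps $\mathcal U$ conformally onto $\mathbb C\setminus(-\infty,0]$, and it maps $\Pi$ into the same set. So $\sigma$ continues to a map $\Pi\to\mathcal U$. On $\Sigma$ we have $\sigma A=\bar A$.

The involution $J$ maps $(\mathcal U\cup\Sigma)\setminus\{1\}$ into $\Pi$. This is clear for $1/A$. For $2-A$ it holds because $|A|<1<|2-A|$, which implies $|\arg(2-A)|\le|\arg A|$. So $\sigma J$ maps this set into $\mathcal U$. Its iterates converge to $1$ on an open set, and hence everywhere by Montel's theorem. The equation
\begin{equation}\label{Eq:Abel}
\Phi^-=\Phi^-\circ\sigma J+1
\end{equation}
therefore extends $\Phi^-$ holomorphically to $(\mathcal U\cup\Sigma)\setminus\{1\}$. Its derivative does not vanish on $(0,1)$.

Assume (\ref{Eq:Phi}). Then $\Phi^-+\frac12$ is purely imaginary on $\Sigma$. In the variable $\zeta=\sqrt K$ it extends by reflection to $\mathbb C\setminus\{0\}$, with a simple pole at $0$. The point $\zeta=\infty$ corresponds to $A=0$.

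Suppose first that the point is isotropic and $\beta<1$. Then $|\sigma J(A)|$ is comparable with $|A|^{(1-\beta)/\beta}$ near $0$, and this exponent is less than $1$. An orbit which starts near $0$ leaves a fixed small neighbourhood after a number of steps comparable with $\log\log(1/|A|)$. By (\ref{Eq:Abel}), $\Phi^-$ is unbounded and is $O(\log\log|\zeta|)$. An isolated singularity cannot have this growth.

In the other cases $\sigma J(A)$ tends to a point $A_*\in(0,1)$ as $A\to0$. So $\Phi^-$ is bounded near $\zeta=\infty$, and $\Phi^-=\Phi^-(0)+c/\zeta$. Thus $\Phi^-(A)-\Phi^-(0)$ has the exact order $A^{\beta/2}$. By (\ref{Eq:Abel}) it also has the order of $\sigma J(A)-A_*$. This order is $A$ in the non-isotropic case and $A^{\beta-1}$ in the isotropic case. Either way $\beta=2$, so the point is not strong.

\subsection{The case $\beta<1/2$}

Now the point is non-isotropic. Put $r=b/a=\beta/(\beta-1)$, so that $k=(1-\beta)(1-rA)A^{-\beta}$. Let $\mathbb H$ be the upper half-plane. The arc $\Sigma=\{\arg k=0\}\subset\mathbb H$, given by the same polar equation as before, starts at $1$. It ends at $1/r<0$ if $\beta>0$, and at $\infty$ if $\beta<0$. Let $\mathcal E=[1/r,1]$ or $[-\infty,1]$ respectively.

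By boundary correspondence, $k$ maps the part of $\mathbb H$ between $\mathcal E$ and $\Sigma$ conformally onto a sector of opening $\pi|\beta|$. It maps the other part conformally onto a wider sector on the other side of the positive axis. The opening of that sector is $\pi(1-\beta)$ if $\beta>0$ and $\pi$ if $\beta<0$. Therefore $\hat\sigma(A)=\overline{\sigma A}$ extends to an anticonformal involution of
\[
U=\{A\in\mathbb H:|\arg k|<\pi|\beta|\}.
\]
It is continuous on the closure of $U$ in the sphere, its fixed set is $\bar\Sigma$, and $\partial U=\mathcal E\cup\hat\sigma\mathcal E$.

Assume (\ref{Eq:Phi}), and define $\Psi(\tau)=1-c/\tau+\dots$ near $\infty$ by $\Phi(\Psi(\tau))=-\tau-\frac12$. Then
\begin{equation}\label{Eq:Psi}
\Psi(-\bar\tau)=\hat\sigma\Psi(\tau),\qquad\Psi(-1-\bar\tau)=2-\overline{\Psi(\tau)},\qquad
\Psi(\tau+1)=\hat\sigma\bigl(2-\overline{\Psi(\tau)}\bigr).
\end{equation}

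\medskip\noindent{\em Step 1: $\Psi$ extends to a holomorphic map $\mathbb H\to U$.} Let $\Im\tau>y_0\ge0$ be the largest half-plane to which it extends with values in $U$. Since $\beta$ is rational, $\Psi(\tau)$ is an algebraic function of $\Psi(\tau+l)$ for each $l$. So $\Psi$ extends continuously to the boundary line, and (\ref{Eq:Psi}) holds there.

Suppose that $y_0>0$. If all boundary values were in $U$, then (\ref{Eq:Psi}) would extend $\Psi$ to a larger half-plane. So $\Psi(\tau_0)\in\partial U$ for some $\tau_0$ on the line. Replacing $\tau_0$ with $-\bar\tau_0$ if necessary, we have $\Psi(\tau_0)\in\mathcal E$. Then $2-\Psi(\tau_0)$ lies in $\bar U\cap[1,\infty]\subset\hat\sigma\mathcal E$, so $\Psi(\tau_0+1)\in\mathcal E$. By induction $\Psi(\tau_0+l)\in\mathcal E$ for all $l\ge0$. This is impossible, because near $\infty$ the function $\Psi$ is real only on the real axis.

\medskip\noindent{\em Step 2: $\beta<0$.} Let $(t_0,\infty)$ be the largest ray on which $\Psi$ is real and finite. There $\Psi$ is analytic, $\Psi'>0$ and $\Psi<1$, so $\Psi\in\mathcal E$. We have $t_0>-\infty$, because $\Psi>1$ near $-\infty$. By (\ref{Eq:Psi}), $\Psi\ge0$ on $(t_0+1,\infty)$. If $\Psi(t_0+1)$ were positive, (\ref{Eq:Psi}) would make $\Psi$ real and finite near $t_0$. Hence
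\[
\Psi(t_0+1)=0,\qquad\Psi(t_0)=2-\hat\sigma(0).
\]
For $\beta>0$ we have $\hat\sigma(0)=\infty$, while $\mathcal E$ is bounded. So $\beta<0$. Put $\lambda=-\beta\in(0,1)$. Then $\hat\sigma(0)=1/r=1+1/\lambda$.

\medskip\noindent{\em Step 3: $2t_0$ and $1/r$ are integers.} By (\ref{Eq:Psi}) and injectivity near $\infty$, the map $\Psi$ is injective on $\mathbb R$ and omits the values $1$ and $\infty$. So it takes the value $0$ only at $t_0+1$, and the value $1/r$ only at $-t_0-1$. At all other finite points of $\bar U$ the map $\hat\sigma$ extends locally to an anticonformal map. Write
\[
W(s)=\Psi\,(1-r\Psi)^{1/\lambda}\Big|_{\tau=t_0+1+s}=w_1s+w_2s^2+\dots,
\]
so that $k(\Psi(t_0+1+s))=(1-\beta)W(s)^\lambda$. By Step 1 we have the Nevanlinna representation $\Psi(\tau)=1+\int(t-\tau)^{-1}d\mu(t)$, with a positive measure $\mu$ supported in $(-\infty,t_0]$. Hence $\Psi''(t_0+1)<0$, and so $w_1>0>w_2$.

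By (\ref{Eq:Psi}), $\Psi(t_0+s)$ is a locally biholomorphic function of $W(s)^\lambda$. In particular it is branched at $s=0$. The same then holds for $\Psi(t_0-l+s)$, $l=1,2,\dots$, up to and including an index with $t_0-l=-t_0-1$. There must be such an index, because $\Psi$ is analytic near $\infty$. So $2t_0\in\mathbb Z$.

The first identity in (\ref{Eq:Psi}) gives a second expression for $k(\Psi(-t_0-1+s))$. Comparing the two, we obtain
\[
\mathcal H\bigl((w_1s+w_2s^2+\dots)^\lambda\bigr)=(w_1s-w_2s^2+\dots)^\lambda
\]
for some biholomorphic germ $\mathcal H$ which fixes $0$. Since $w_2\ne0$, the coefficients of $s^{1+\lambda}$ can agree only if a higher power in $\mathcal H$ contributes. This means that $l\lambda=1+\lambda$ for an integer $l$. So $m=1/r$ is an integer, and $m\ge3$.

\medskip\noindent{\em Step 4: the contradiction.} Put $A_l=\Psi(t_0-l)$. Then $A_0=2-m$, and $A_l=m$ for $l=2t_0+1$. Let $Q(A)=A(m-A)^{m-1}$. The number $2-A_{l+1}=\overline{\hat\sigma A_l}$ is a root of $Q(\,\cdot\,)=Q(A_l)$. It differs from $A_l$, since otherwise $A_l$ would be a real fixed point of $\hat\sigma$, that is, $A_l=1$.

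Let $m\ge5$. Then $m-2$ does not divide $m$. So there is a non-Archimedean valuation $v$ on $\overline{\mathbb Q}$ with $v(A_0/m)>0$. Put $g_l=A_l/m$, and suppose that $0<v(g_l)\le v(g_0)$. By the Newton polygon, every root $g\ne g_l$ of $g(1-g)^{m-1}=g_l(1-g_l)^{m-1}$ has $v(1-g)=v(g_l)/(m-1)$. Since $g_{l+1}=g_0+(1-g)$ for such a root, we get $v(g_{l+1})=v(g_l)/(m-1)$. So $v(g_l)>0$ for all $l$, and $A_l$ never equals $m$.

Let $m=3$ or $4$. By (\ref{Eq:Psi}) and injectivity, on the real axis $\Re\Psi=1$ only at $\tau=-\frac12$, and $\Psi\in\Sigma$ only at $\tau=0$. So the inequalities $\Re\Psi(\tau)<1$ and $\arg k(\Psi(\tau))<0$ together imply $-\frac12<\tau<0$. Since $2t_0\in\mathbb Z$, no $A_l$ satisfies both. But one of them does, as we now check, using $\arg k=\frac1{m-1}\arg A+\arg(m-A)$. Each of the equations below has exactly one root in $\mathbb H$.
\begin{itemize}
\item For $m=4$ the number $A_1\in\mathbb H$ solves $A^3+8A^2+32A+112=0$. So $A_1\approx-1.09+4.25i$ and $\arg k(A_1)\approx-5^\circ$.
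\item For $m=3$ the numbers $A=A_l$ and $B=2-A_{l+1}$ satisfy $B^2+(A-6)B+(A-3)^2=0$. So $A_1=\frac12(-3+i\sqrt{15})$, $A_2\approx0.17+3.62i$ and $\arg k(A_2)\approx-8^\circ$.
\end{itemize}
This completes the proof of Theorem~\ref{Thm:stokes}(a).\qed

\subsection{The first Stokes constant of a flex}

An ordinary flex is non-isotropic. It has $(a,b)=(1,3)$ if it is finite and $(a,b)=(-1,2)$ if it lies at infinity, so $\beta=\frac32$ or $\frac23$. We show that $\chi_1\ne0$ by the maximum principle.

The arc $\Sigma\cap\mathbb H$ joins $1$ to $A_0$, where $A_0=0$ for $\beta=\frac32$ and $A_0=-\frac12$ for $\beta=\frac23$. Let $U_+$ be the unbounded component of $\mathbb H\setminus\Sigma$. By (\ref{Eq:ImK}), $\Im K>0$ on $U_+$ and on the ray $(-\infty,A_0)$. So $\sigma$ continues to these sets and maps them into $\mathcal U\cap\{\theta<0\}$.

The image lies in the open lower half of the unit disc. This is clear for $\beta=\frac32$. For $\beta=\frac23$ we have $0<\arg k\le\frac\pi3$ on these sets, whereas $k$ maps $\mathcal U\cap\{-\pi<\theta<0\}$ onto the sector $0<\arg k<\frac{2\pi}3$.

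It follows that $\sigma J$ maps $\{\Re A\le1\}\setminus\{1\}$ into the unit disc and preserves the sign of $\Im A$. By (\ref{Eq:Abel}), $\Phi^-$ extends holomorphically to this set. It is bounded away from $A=1$. Its imaginary part has the sign opposite to that of $\Im A$, because this is so in the petal. By (\ref{Eq:sym}) the function
\[
u(A)=\Im(\Phi^--\Phi^+)=\Im\Phi^-(A)+\Im\Phi^-(\sigma A)
\]
is bounded and harmonic in the horn $U_+\cap\{\Re A<1\}$. It vanishes on $\Sigma$, where $\sigma A=\bar A$. It vanishes on the line $\Re A=1$, where $JA=\bar A$. On the remaining side $(-\infty,A_0)$ it is positive. Hence $u>0$ throughout the horn.

Near the tip $A=1$, in the coordinate $\tau=\Phi^-$, the horn is asymptotic to the half-strip $-\frac12<\Re\tau<0$, $\Im\tau\to-\infty$. There
\[
u=-\Im\sum_{l\ge1}\chi_le^{-2\pi il\tau}.
\]
If the first non-zero coefficient had $l\ge2$, then $u$ would change sign in the half-strip. So $\chi_1\ne0$, which proves Theorem~\ref{Thm:stokes}(b).\qed

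\end{document}
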